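# Bounds of Behrend shape for Roth's theorem in the squares and other polynomial sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $c_1,\dots,c_s$ be non-zero integers with sum zero, where $s\ge5$. We prove that if $A\subseteq\{1,\dots,X\}$ contains no solution of $c_1x_1^2+\dots+c_sx_s^2=0$ in distinct integers, then $|A|\ll X\exp(-(\log X)^\gamma)$ for an absolute constant $\gamma>0$. The bound of Browning and Prendiville saves a power of $\log\log\log X$. Behrend's construction shows that the new bound has the right shape. We prove the analogous theorem for every integer polynomial of degree at least two.

## 1. Introduction

Let $P\in\mathbb Z[x]$ have degree $k\ge2$, and let $c_1,\dots,c_s$ be non-zero integers with sum zero. Call a set *solution-free* if
$$c_1P(x_1)+\dots+c_sP(x_s)=0\tag{1}$$
has no solution in pairwise distinct elements of the set.

### Previous results

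For $P(x)=x^2$ and $s\ge5$, Browning and Prendiville [BP] proved that a solution-free $A\subseteq\{1,\dots,X\}$ satisfies
$$|A|\ll X(\log\log\log X)^{-s/2+1+\varepsilon}.$$
They used Green's transference principle [G]. Chow [Ch] extended the method to higher powers and to primes, and Chapman and Chow [CC] proved density regularity for general $P$. The transference step has since been sharpened [CCH] using the theorem of Kelley and Meka [KM]. However, it relies on Fourier decay of a majorant, and for the squares the $W$-trick gives decay of only a power of $\log X$.

More is known when the equation contains a translation-invariant configuration. For squares with $s\ge7$ and at least two coefficients of each sign, Henriot [He] obtained $|A|\ll X(\log X)^{-c}$. For such equations, the argument of [BP, §1] also transfers any bound in Szemerédi's theorem, including the quasi-polynomial bound announced in [O]. As noted in [BP], this route cannot treat
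$$x_1^2+x_2^2+x_3^2+x_4^2=4x_5^2 .$$
The same obstruction occurs in any number of variables if only one coefficient is negative. To my knowledge, even $|A|\ll X/\log X$ was not known for the displayed equation.

### The new result

**Theorem.** *Let $t$ be a positive integer such that*
$$\int_0^1\Big|\sum_{x\le X}e(\theta P(x))\Big|^{2t}d\theta\ll X^{2t-k}(\log X)^{O(1)}.\tag{2}$$
*If $s\ge2t+1$, then every solution-free $A\subseteq\{1,\dots,X\}$ satisfies*
$$|A|\ll_{P,\mathbf c}X\exp\big(-(\log X)^{\gamma}\big),$$
*where $\gamma>0$ depends only on $k$. In particular, this holds unconditionally for $s\ge\min(2^k+1,\ k^2+k+3)$, which includes five squares and nine cubes.*

Estimate (2) holds for $t=2^{k-1}$ by Hua's lemma [Hu, Theorem 4]. It holds for $t=k(k+1)/2+1$ by the sharp supercritical form of Vinogradov's mean value theorem [BDG]. Diagonal solutions show that (2) forces $t\ge k$. For large $k$, the results of [Ch, CC] need somewhat fewer variables than our unconditional range.

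The shape of the bound is optimal. Suppose only one $c_i$ is negative, and pull back under $P$ a random translate of a Behrend set [B] in an interval of length $O(X^k)$. This gives a solution-free set of size $X\exp(-O(\sqrt{\log X}))$.

Partial summation and the pigeonhole principle give the following.

**Corollary.** *Under the same hypotheses, every set of positive integers with divergent reciprocal sum contains a solution of (1) in distinct integers. For $n\ge2$, every $n$-colouring of $\{1,\dots,X\}$ has a monochromatic solution in distinct integers once $X\ge\exp(C(\log n)^{C})$.*

For squares, the colouring bound in [BP] is triply exponential in $n$.

### The method

The starting point is Schoen's treatment of a large spectrum of the form $X+H$ [S, Lemma 13]. He applies Parseval's identity over translates to move the Fourier mass on $X+H$ to mass on $X$ for the fibres $(A+t)\cap B$. He then applies a Chang-type inequality to those fibres.

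Here the role of $X$ is played by the rationals of small denominator, where the Fourier transform of the polynomial's values is large. We iterate Schoen's identity (see (12)), so that the fibres become products of many translates. To these we apply a level-$d$ inequality modelled on that of Green and Sawhney [GS].

The masses of the fibres are controlled by Kelley–Meka sifting, in the spirit of the grid norms of [KLM]. Our functions are too sparse to be sifted, so we sift level sets of their dual functions instead.

## 2. Conventions and tools

We may assume that $P$ has positive leading coefficient. Put
$$L=(\log X)^\gamma,\quad r=24k,\quad r'=\tfrac r{r-1},\quad D=L^{211},\quad R=e^{L^{215}},\quad w=L^{400r},\quad R_1=X^{1/(2r)},$$
$$p=2\lceil L^2\rceil,\qquad m=2\lceil L^4\rceil,\qquad n=2\lceil L^{220}\rceil.$$
By dyadic pigeonholing, at the cost of halving $\gamma$, it suffices to prove the following: for large $X$, no $A\subseteq(X,2X]$ with $|A|\ge e^{-L}X$ is solution-free. Fix such a set $A$. Implied constants may depend on $P,\mathbf c,t$, and $o(1)$ terms are uniform as $X\to\infty$.

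A quantity is *moderate* if it is at most $\exp(O(L^{C}))$ with $C=C(k)$. It is *tiny* if it is $O(X^{-c})$ for a fixed $c>0$. Only finitely many exponents $C$ occur, and we choose $\gamma$ so that $C\gamma<1/2$ for all of them. Thus a moderate quantity times a tiny one is tiny.

Write $\widehat f(\theta)=\sum_yf(y)e(-\theta y)$. Norms on $\mathbb Z$ use counting measure unless a weight is shown. The uniform probability measure on a set $E$ is $\mu_E$. An integer is *rough* if it has no prime factor $\le w$. For $\xi\in\mathbb Q/\mathbb Z$, let $\operatorname{den}\xi$ be its denominator. Let $\mathcal R$ be the set of $\xi$ with rough denominator at most $R_1$. The letter $\ell$ denotes a prime.

We use Weyl's inequality, the large sieve, moments of the divisor function, and two facts about an integer polynomial $h$ of degree at most $k$:

* If $h-h(0)$ has content coprime to $q$, then $|\mathbb E_{z\bmod q}\,e(h(z)/q)|\ll q^{-1/k}$ [St].
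* If $h$ has content coprime to $q$, then it has $O(q^{1-1/k})$ roots modulo $q$ [Ko].

### Bohr sets

Given a scale $N$ and a finite $\Gamma\subset\mathbb R/\mathbb Z$, put
$$|y|_\Gamma=\max\Big(\frac{|y|}N,\ \max_{\theta\in\Gamma}\|\theta y\|\Big),\qquad B(\Gamma,u,\rho)=\{y\in u\mathbb Z:|y|_\Gamma\le\rho\}.$$
This set $B$ has *rank* $d=|\Gamma|$, *step* $u$ and *radius* $\rho$. For $\rho\le1$, pigeonholing gives $|B|\ge(\rho/2)^{d+1}N/u$.

Write $B_\eta$ for the set with radius $\eta\rho$. Call $B$ *regular* if $\big||B_{1+\eta}|/|B|-1\big|\le100(d+1)|\eta|$ whenever $|\eta|\le1/(100(d+1))$. Some $B_\eta$ with $\eta\in[1/2,1]$ is regular [Bo3].

Call $B$ *tame* if $u\le R$, $d\le L^{105}$ and $e^{-L^{105}}\le\rho\le2e^{-L}$. Then $|B|\ge e^{-D}N/u$. Every Bohr set below is tame, except those used only to take a greatest common divisor.

For regular $B$, put $B^+=B_{1+e^{-L/2}}$, and fix a regular $B^-=B_\eta$ with $e^{-L}/2\le\eta\le e^{-L}$. Then $|B^+|=(1+o(1))|B|$, and $B^+$ contains the sum of $B$ and any bounded number of copies of $B^-$. The probability measure
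$$v_B=\mu_{B^+}*\mu_{B^-}$$
is at most $1/|B^+|$ everywhere, with equality on every such sumset.

**Lemma 1 (Schoen–Sisask almost-periodicity).** *Let $0<\varepsilon<1/2$ and $K\ge2$. Let $E$ be a tame Bohr set of rank $d$, step $u$ and radius $\rho$. Let $A_1,A_2$ be non-empty subsets of translates of $u\mathbb Z\cap[-N/100,N/100]$, and let $S\subseteq A_1+A_2$. Suppose $|A_2+E|\le K|A_2|$ and $|S|\le K|A_1|$.*

*Then there is a regular Bohr set $E'\subseteq E$ of step $u$, rank at most $d+O(\varepsilon^{-2}\log^4(K/\varepsilon))$, and radius between $\rho(\varepsilon/(K(d+1)))^{O(1)}$ and $\rho$, such that*
$$|\mu_{A_1}*\mu_{A_2}(S-x)-\mu_{A_1}*\mu_{A_2}(S)|\le\varepsilon\qquad(x\in E').$$

This is [SS, Theorem 5.4], stated there for finite abelian groups. To transfer it, translate the sets to the origin, put $M=\lfloor N/u\rfloor$, and identify $uy$ with $y\bmod M$ for $|y|<M/2$. Round each $u\theta$, $\theta\in\Gamma$, to a multiple of $1/M$, and adjoin the frequency $1/M$. This gives a regular Bohr set of $\mathbb Z/M\mathbb Z$ inside $E$, with radius $\gg\rho$. Conversely, a Bohr set with frequencies $j/M$ contains one of ours with frequencies $j/(uM)$ and comparable radius. The condition $|S|\ge|A_1|$ in [SS] is met by adding to $S$ points far from $A_1+A_2$.

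## 3. Polynomial values on a residue class

Let $b$ and $1\le Q\le e^{w^2}$ be integers. Let $\kappa$ be the content of $P(b+Qz)-P(b)$, and put
$$P_*(z)=\frac{P(b+Qz)-P(b)}\kappa,\qquad N=\frac{X^k}\kappa .$$
Both $Q$ and $\kappa$ are moderate. Call $(b,Q)$ a *frame* if, for every $\ell\le w$, the polynomial $P_*$ is congruent coefficientwise modulo $\ell$ to $a_\ell z$ for some $a_\ell\not\equiv0$.

Given a frame, put $\nu(P_*(z))=P_*'(z)$ for integers $z$ with $b+Qz\in[X/2,3X]$, and put $\nu=0$ elsewhere. Let $f$ be the part of $\nu$ coming from $b+Qz\in A$. Then $\|\nu\|_\infty\ll QN/X$ and $\|\nu\|_1\ll N$.

Let $J$ be the image of $[X/2,3X]$ under $x\mapsto(P(x)-P(b))/\kappa$. It contains all points within $o(N)$ of the support of $f$; call these points *interior*. Put
$$S(\xi)=\mathbb E_{z\bmod\operatorname{den}\xi}\,e(-\xi P_*(z)),\qquad \mathfrak s(y)=\sum_{\xi\in\mathcal R}S(\xi)e(\xi y).$$
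We have $S(\xi)\ll(\operatorname{den}\xi)^{-1/k}$. By Hensel's lemma, $P_*$ permutes the residues modulo any power of a prime $\ell\le w$. Hence $S(\xi)=0$ unless $\operatorname{den}\xi$ is rough.

**Lemma 2.** *In every frame:*

(a) *$N^{-1}\|\widehat\nu-\widehat{\mathfrak s1_J}\|_\infty$ is tiny.*

(b) *If $|\phi|\le\nu$, then $N^{1-2t}\int|\widehat\phi|^{2t}$ is moderate, and $\int|\widehat\phi|^{2t+1/2}\ll(\log X)^{O(1)}N^{2t-1/2}$.*

*Proof.* (a) Suppose $\theta$ is within $R_1^3/N$ of some $\xi$ with $\operatorname{den}\xi\le R_1$. Split $z$ into classes modulo $\operatorname{den}\xi$ and compare sums with integrals. This gives
$$\widehat\nu(\theta)=S(\xi)\widehat{1_J}(\theta-\xi)+O(NR_1^4Q/X).$$
The other fractions contribute $O(R_1^4)$ to $\widehat{\mathfrak s1_J}(\theta)$.

For all other $\theta$ we have $\widehat{\mathfrak s1_J}(\theta)\ll N/R_1$. Let $a_*$ be the leading coefficient of $P_*$, which is moderate. Dirichlet's theorem gives a reduced fraction $a/q$ with $q\le(X/Q)^kR_1^{-1/2}$ and $|qa_*\theta-a|\le R_1^{1/2}(X/Q)^{-k}$. Our assumption on $\theta$ forces $q>R_1^{1/2}$. Weyl's inequality and partial summation then show that $\widehat\nu(\theta)/N$ is tiny.

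(b) The first claim follows from (2) by orthogonality. Consequently, for any fixed $c>0$, the set where $|\widehat\phi|\le X^{-c}N$ contributes acceptably to the second claim.

For the large values we follow Bourgain [Bo2]. Let $\Delta$ be a $1/N$-separated set on which $|\widehat\phi|\ge\eta N$, where $\eta\ge X^{-c}$ and $c$ is small. Cauchy–Schwarz gives $\eta^2|\Delta|^2N\ll\sum_{\theta,\theta'\in\Delta}|\widehat\nu(\theta-\theta')|$. Apply (a) and Hölder's inequality, and majorise by a Poisson kernel:
$$\eta^{2k}|\Delta|^2\ll\sum_{\theta,\theta'\in\Delta}\sum_{q\le R_1}\sum_{a\bmod q}\frac{q^{-1}}{(1+N\|\theta-\theta'-a/q\|)^2}\ll\frac1N\sum_ye^{-|y|/N}\Big|\sum_{\theta\in\Delta}e(\theta y)\Big|^2\sum_{q\le R_1,\ q\mid y}1 .$$
The term $y=0$ is negligible. By Hölder's inequality, divisor moments and the large sieve, the remaining terms are $\ll_\varepsilon(\log X)^{O_\varepsilon(1)}|\Delta|^{1+\varepsilon}$.

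Thus $\{|\widehat\phi|\ge\eta N\}$ has measure $\ll(\log X)^{O(1)}\eta^{-2k-1/4}/N$. Sum dyadically over $\eta$, using $t\ge k$. ∎

Call $\Gamma$ *primitive* if the elements of $B(\Gamma,1,R^{-10})$ have greatest common divisor $1$.

**Lemma 3.** *Let $\Gamma$ be primitive and let $E=B(\Gamma,1,\rho)$ be regular. Let $v=\mu_E*\mu_{E'}$, where $E'$ is any tame Bohr set of step $1$.*

(a) *For $u\le R$, the measure $v$ gives mass $(1+o(1))/u$ to each class modulo $u$.*

(b) *For fixed $0<c\le1$, we have $\sum_{1<\operatorname{den}\xi\le\sqrt X}|\widehat v(\xi)|(\operatorname{den}\xi)^{-c}\le R^{-c/2}$.*

(c) *For a fixed integer $C\ne0$ and interior $y$, we have $\sum_x\nu(y+Cx)v(x)=1+o(1)$. The same holds with $\mu_E$ or $\mu_{E^+}$ in place of $v$.*

*Proof.* If $1<\operatorname{den}\xi\le R$, choose $x\in B(\Gamma,1,R^{-10})$ with $\xi x\notin\mathbb Z$. Regularity gives $|1-e(\xi x)|\,|\widehat{\mu_E}(\xi)|\le R^{-9}$, so $|\widehat v(\xi)|\le R^{-8}$. This proves (a).

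The large sieve and Cauchy–Schwarz give $\sum_{\operatorname{den}\xi\le\sqrt X}|\widehat v(\xi)|\ll e^D$. Using this for the denominators above $R$ proves (b).

Since $\int|\widehat v|\le e^D/N$, Lemma 2(a) lets us replace $\nu$ by $\mathfrak s$ in (c). Multiplication by $C$ preserves rough denominators, so (b) gives the claim for $v$. Finally, up to factors $1+o(1)$, both $\mu_E$ and $\mu_{E^+}$ lie between the two measures $\mu_{E^-}*\mu_{E_{1\pm2e^{-L/2}}}$. ∎

## 4. Reduction to a moment estimate

A *state of level $j$*, where $0\le j\le L^3$, consists of a frame and a regular Bohr set $B_0=B(\Gamma,1,\rho)$ with $\Gamma$ primitive, such that
$$Q\le e^{wL^2+jL^{400}},\qquad|\Gamma|\le jL^{101},\qquad e^{-(j+1)L^{101}}\le\rho\le e^{-L},$$
$$\|f*\mu_{B_0}\|_\infty\ge(1+1/L)^je^{-2L}.$$

A state of level $0$ exists. Let $W=\prod_{\ell\le w}\ell$. When $P'(x)\ne0$, let $v(x)$ be its $w$-smooth part. The classes $x+v(x)W\mathbb Z$ partition these integers. By Taylor's formula, each class satisfies the congruence condition for a frame.

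If $v(x)>e^{2kwL}$, then $P'(x)$ is divisible by a power, exceeding $e^{2kL}$, of some $\ell\le w$. This happens for only $O(we^{-2L}X)$ values $x\in(X,2X]$. Hence $A$ has relative density $\gg e^{-L}$ in a frame with $Q\le e^{O(wL)}$. Take $\Gamma=\emptyset$ and average.

By Lemma 3(c), every state has level $O(L^2)$. **Fix a state of maximal level $j$, and put $\alpha=(1+1/L)^je^{-2L}$.** Call a regular Bohr set *permissible* if it has step at most $R$, rank at most $|\Gamma|+L^{100}$, and radius in $[\rho e^{-L^{100}},\rho]$.

**Lemma 4.** *Let $E$ be permissible and let $C\ne0$ be a fixed integer. For every $y$,*
$$\mathbb E_{x\in E}f(y+Cx)\le(1+o(1))\,\alpha\,\mathbb E_{x\in E^+}\nu(y+Cx)+R^{-2}.$$

*Proof.* Write $E=B(\Gamma',u,\rho')$ and put $q=|C|\gcd B(\Gamma',u,R^{-L^2})$. The size bound for Bohr sets gives $q\le e^{L^{330}}$.

Split $\nu$ and $f$ into pieces $\nu^{(a)},f^{(a)}$ according to the class $a$ of $z$ modulo $q$. Write
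$$P_*(a+qz)-P_*(a)=qg_aP_a(z),$$
where $P_a$ has content $1$. The integers $P_*^{(i)}(a)/i!$, $1\le i\le k$, have no common factor. So $g_a$ divides both $P_*'(a)$ and $q^{k-1}$, and hence divides $\gcd(P_*'(a),q)^{k-1}$. In particular $g_a$ is rough, and $(b+Qa,Qq)$ is a frame with polynomial $P_a$.

The proportion of $a$ with $\gcd(P_*'(a),q)>R^L$ is
$$\ll\sum_{\substack{d\mid q,\ d\text{ rough}\\ d>R^L}}d^{-1/k}\le R^{-L/(2k)}\prod_{\ell\mid q,\ \ell>w}(1-\ell^{-1/(2k)})^{-1}\ll R^{-L/(2k)}.$$
These classes contribute $O(R^{-L/(2k)}N/|E|)\le R^{-2}$ to the left side.

Consider any other $a$, and put $h=qg_a$. The new frame has scale $N/h$. Its functions $\nu_a,f_a$ satisfy $\nu^{(a)}(P_*(a)+hy')=g_a\nu_a(y')$, and likewise for $f$.

Let $\Gamma_a=(h/C)\Gamma'$. With each norm taken at its own scale,
$$|hy'/C|_{\Gamma'}\le|y'|_{\Gamma_a}\le|C|\,|hy'/C|_{\Gamma'}.$$
The integers $y'=Cx/q$ with $x\in B(\Gamma',u,R^{-L^2})$ have no common factor. They satisfy $|y'|_{\Gamma_a}\le|C|g_aR^{-L^2}\le R^{-10}$. Thus $\Gamma_a$ is primitive.

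Choose a regular $B_a=B(\Gamma_a,1,\rho_a)$ with $e^{-L}\rho'/2\le\rho_a\le e^{-L}\rho'$. Maximality of the level gives $f_a*\mu_{B_a}<(1+1/L)\alpha$. By Lemma 3(c), it follows that $f_a*\mu_{B_a}\le(1+o(1))\alpha\,\nu_a*\mu_{B_a}$ everywhere. In the old coordinates this says
$$\mathbb E_{x'\in B_a}f^{(a)}(y_1+hx')\le(1+o(1))\alpha\,\mathbb E_{x'\in B_a}\nu^{(a)}(y_1+hx')\qquad(y_1\in\mathbb Z).$$
Sum over $y_1=y+Cx$ with $x\in E+(h/C)B_a$, noting that $(h/C)B_a\subseteq E_{e^{-L}}$. Then sum over $a$. ∎

Put
$$B=B_0^-,\qquad B'=B^-,\qquad B''=(B')^-,\qquad v'=\mu_{B'}*\mu_{B''},\qquad C_i=c_1\cdots c_s/c_i.$$
Let $\alpha_i(y)$ be the average of $x\mapsto f(y+C_ix)$ against $\mu_B$ if $i\le2$, and against $v'$ if $i\ge3$.

By Lemmas 3 and 4, $\alpha_i(y)\le(1+o(1))\alpha$ at interior points. On the other hand, if $f*\mu_{B_0}(y_*)\ge\alpha$, then each $\alpha_i$ has mean at least $(1-o(1))\alpha$ on $y_*+B_0^+$. So there is an interior $y_0$ with $\alpha_i(y_0)=(1+o(1))\alpha$ for every $i$. Define
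$$F_i(x)=\frac{f(y_0+C_ix)1_B(x)}\alpha\quad(i=1,2),\qquad\pi_i(x)=\frac{f(y_0+C_ix)v'(x)}{\alpha_i(y_0)}\quad(i\ge3).$$
Each $\pi_i$ is a probability measure, and $\|F_i\|_1=(1+o(1))|B|$.

**Proposition 5.** *For $F\in\{F_1,F_2\}$ and $\pi\in\{\pi_3,\dots,\pi_s\}$,*
$$\int|\widehat F|^2|\widehat\pi|^{2t-1}\le(1+o(1))|B|.$$

*Proof of the Theorem, assuming Proposition 5.* Let $I=F_1*F_2*\pi_3*\dots*\pi_s(0)$. Let $I_0$ be the same expression with each $F_i$ replaced by $F_i*\mu_{B'}$.

By Lemmas 3 and 4, $F_i*\mu_{B'}\le1+o(1)$. This function is supported on $B^+$ and has sum $(1+o(1))|B|$. Hence $\|F_i*\mu_{B'}-1_B\|_2^2=o(|B|)$, and regularity gives $I_0=(1+o(1))|B|$.

By Hölder's inequality,
$$|I-I_0|\le\max_{F,\pi}\int(1-\widehat{\mu_{B'}}^{\,2})|\widehat F|^2|\widehat\pi|^{s-2}.$$
Proposition 5 gives $\int|\widehat F|^2|\widehat\pi|^{s-2}\le(1+o(1))|B|$, while
$$\int\widehat{\mu_{B'}}^{\,2}|\widehat F|^2|\widehat\pi|^{s-2}\ge\|F*\mu_{B'}*\pi^{*s}\|_2^2\ge\frac{\|F\|_1^2}{|B^+|}=(1+o(1))|B|.$$
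Thus $I=(1+o(1))|B|$.

Since $\sum c_i=0$, every tuple counted by $I$ gives a solution of (1) in $A$. Its weight is at most $N^2X^{-s}$ times a moderate factor. So $A$ contains at least $X^{s-k-o(1)}$ solutions.

By Hölder's inequality and (2), the number of solutions with two equal coordinates is
$$\ll X\int\Big|\sum_{x\le2X}e(\theta P(x))\Big|^{s-2}d\theta\ll X^{s-k-1+k/(2t)+o(1)}\le X^{s-k-1/2+o(1)}.$$
Hence some solution has distinct coordinates. ∎

The rest of the paper proves Proposition 5. Fix $F$ and $\pi$.

## 5. A model for the convolution

Let $\nu',\nu''$ be the functions $\nu(y_0+C_i\,\cdot)$ belonging to $F$ and $\pi$ respectively. Define $\mathfrak s',\mathfrak s''$ in the same way. These have expansions over $\mathcal R$ with coefficients $S',S''\ll(\operatorname{den}\xi)^{-1/k}$ and $S'(0)=S''(0)=1$. Lemma 2 carries over to $\nu'$ and $\nu''$, by detecting the class $y_0\bmod C_i$ with additive characters.

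Put $V=|B^+|v_B$ and
$$g_0=F*\pi^{*(t-1)},\qquad G=V\cdot\big(\nu'*(\nu''v_{B'})^{*(t-1)}\big),$$
$$\mathfrak S=\mathfrak s'*(\mathfrak s''v_{B'})^{*(t-1)},\qquad G_1=V\mathfrak S.$$
Then $0\le g_0\le e^{O(L)}G$. We have $\int|\widehat V|\le e^D$ and $\int|\widehat{v_{B'}}|\le e^D/N$. Lemma 2 therefore shows that
$$\|G\|_2^2/N\text{ is moderate},\qquad\|\widehat G-\widehat{G_1}\|_\infty/N\text{ is tiny}.\tag{3}$$

**Lemma 6.** (a) *$\|G_1\|_r^r\le(\log X)^{O(1)}|B|$.*

(b) *If $E\subseteq B''$ is regular and $E^-$ is permissible, then $\|g_0*\mu_E\|_r^r\le(1+o(1))|B|$.*

*Proof.* Let $\sigma$ be any finitely supported probability measure, and put $a=S'(S'')^{t-1}\widehat\sigma$ on $\mathcal R$. We claim that
$$\sum_yv_B(y)(\mathfrak S*\sigma)(y)^r=\sum_{\xi_1+\dots+\xi_r=0}a(\xi_1)\cdots a(\xi_r)+o(1)\ll(\log X)^{O(1)}.\tag{4}$$
Taking $\sigma$ to be the point mass at $0$ then proves (a).

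We have
$$\mathfrak S*\sigma(y)=\sum_\xi S'(\xi)\widehat\sigma(\xi)\Big(\sum_{\xi'}S''(\xi')\widehat{v_{B'}}(\xi-\xi')\Big)^{t-1}e(\xi y).$$
Expand the left side of (4) using variables $\xi_{ih}\in\mathcal R$, with $i\le r$ and $h\le t$. Group the terms by the values of
$$\eta_0=\sum_i\xi_{i1},\qquad\eta_{ih}=\xi_{i1}-\xi_{ih}\quad(h\ge2).$$
Each group is $\ll|\widehat{v_B}(\eta_0)|\prod|\widehat{v_{B'}}(\eta_{ih})|\cdot\Sigma$, where $\Sigma$ is the sum of $\prod_{i,h}(\operatorname{den}\xi_{ih})^{-1/k}$ over the group. Let $q$ be the least common denominator of the $\eta$'s. We bound $\Sigma$ by a product of local sums over $\ell\le R_1$.

*Suppose $\ell\nmid q$.* The $\ell$-parts of $\xi_{i1},\dots,\xi_{it}$ agree, and $t\ge k$. Use the linear relation to eliminate a variable with the largest denominator. The local sum is then at most
$$1+r\sum_{j\ge1}\ell^{-j}(j+1)^{r-1}=1+O(1/\ell).$$

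*Suppose $\ell^j\,\|\,q$ with $j\ge1$.* In every term some variable has denominator at least $\ell^j$. Extract a factor $\ell^{-j/(2rk)}$, leaving the exponent $-(1-\frac1{2r})/k$ on every denominator. Apply Young's inequality in $i$ and Hölder's inequality in $h$. What remains is at most
$$\Big(\sum_{j'\ge0}\ell^{\,j'}\ell^{-j'(1-1/(2r))r'}\Big)^{r/r'}=O(1),$$
because $(1-\frac1{2r})r'>1$.

Thus $\Sigma\ll(\log X)^{O(1)}q^{-1/(3rk)}$. Since $q^{rt}$ is at least the product of the denominators of the $\eta$'s, Lemma 3(b) shows that the groups with $q>1$ contribute $o(1)$ in total. This proves (4).

For (b), put $E_0=E^-$, $\sigma_0=\mu_{E_0^+}$ and $\sigma=\sigma_0^{*t}$. Since $\mu_E\le(1+o(1))\mu_{E^+}*\mu_{E_0}^{*t}$, it suffices to bound $g_0*\mu_{E_0}^{*t}$. With $\varepsilon_0=\alpha^{-1}R^{-2}$, Lemma 4 gives
$$F*\mu_{E_0}\le(1+o(1))\,\nu'*\sigma_0+\varepsilon_0,\qquad\pi*\mu_{E_0}\le(1+o(1))(\nu''v_{B'})*\sigma_0+2\varepsilon_0v_{B'}.$$
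Here $\|\nu''v_{B'}\|_1=1+o(1)$ and $\|\nu'*\sigma_0\|_\infty\ll Re^D$. So the terms containing $\varepsilon_0$ contribute $o(1)$ pointwise to the convolution. Using Lemma 2(a) and $\int|\widehat\sigma|\le R^2/N$, we obtain
$$g_0*\mu_{E_0}^{*t}\le(1+o(1))\,\mathfrak S*\sigma+o(1)$$
on the support of the left side, where $V=1$.

By (4) and Young's inequality, it remains to show that $\sum_{\xi\ne0}|a(\xi)|^{r'}=o(1)$. Put $\delta=r'-1$, and let $x,x'$ be independent with law $\sigma_0$. Then
$$\sum_{\xi\ne0}|a(\xi)|^{r'}\ll\sum_{\substack{1<q\le R_1\\q\text{ rough}}}q^{-r'}\sum_{j\bmod q}|\widehat{\sigma_0}(j/q)|^2=\sum_{\substack{1<q\le R_1\\q\text{ rough}}}q^{-\delta}\,\mathbb P(q\mid x-x').$$
The event $x=x'$ contributes at most $R_1R^2/N=o(1)$. The rest is at most $\mathbb E\,(\Psi(x-x')-1)1_{x\ne x'}$, where
$$\Psi(y)=\prod_{\ell\mid y,\ \ell>w}(1+2\ell^{-\delta}).$$
With $M=w^\delta\ge L^{400}$, the function $\Psi^M$ is at most the cube of the divisor function. Since $\sigma_0\le R^2/N$,
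$$\mathbb E\,\Psi(x-x')1_{x\ne x'}\le\big(R^2(\log X)^{O(1)}\big)^{1/M}=1+o(1).\qquad∎$$

By (3), we can choose a moderate $H\ge1$ with $\|g_0\|_2^2\le HN/R$. Put $g=\min(g_0,H)$. Then
$$\|g_0-g\|_1\le N/R.\tag{5}$$
The next lemma says that products of translates of $g$ behave like dense functions against the tests we need.

**Lemma 7.** *Let $\lambda\ge0$, with $\|\lambda\|_1\le2$ and $N\|\lambda\|_\infty$ moderate. For $0\le j\le p$ and $\mathbf a\in(B^+)^j$, put*
$$h_{\mathbf a}(y)=\lambda(y)\prod_{i\le j}g(y+a_i).$$
*Let $(\psi_z)$ be a finite family of moderately bounded functions, independent of $\mathbf a$.*

*There are numbers $Y_{\mathbf a}\ge1$ with $\mathbb E\,Y_{\mathbf a}^r\le e^{O((j+1)L)}$ such that, for all but a tiny proportion of $\mathbf a$,*
$$\sum_yh_{\mathbf a}(y)|\varphi(y)|^{q}\le Y_{\mathbf a}\big(\|\varphi\|_{L^{2q}(\lambda)}^q+1\big).\tag{6}$$
*This holds simultaneously for $q\in\{p,m,n\}$ and all $\varphi=\mathbb E_z\Theta(z)\psi_z$ with $|\Theta|$ below a given moderate bound.*

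*Proof.* Bound $g$ by $e^{O(L)}G$, and then replace each $G$ by $G_1$. After expanding $|\varphi|^q$, the error in this replacement is at most a moderate multiple of
$$\mathcal E_{\mathbf a}=\mathbb E_{z_1,\dots,z_q}\Big|\sum_y\lambda(y)\Psi_{\mathbf z}(y)\Big(\prod_iG(y+a_i)-\prod_iG_1(y+a_i)\Big)\Big|.$$
Here $\Psi_{\mathbf z}$ is a product of the $\psi_{z_i}$ or their conjugates. Note that $\mathcal E_{\mathbf a}$ does not depend on $\Theta$.

Telescope the difference of products. Each term has the form $\sum_y\chi(y)(G-G_1)(y+a_i)$, where $\chi$ does not depend on $a_i$. By Parseval's identity, its mean square over $a_i$ is at most $|B^+|^{-1}\|\widehat G-\widehat{G_1}\|_\infty^2\|\chi\|_2^2$.

By (3) and Lemma 6(a), the mean of $N\|\chi\|_2^2$ over the other shifts is moderate. Hence $\mathbb E\,\mathcal E_{\mathbf a}$ is tiny. By Markov's inequality, the error is at most $1$ outside a tiny proportion of $\mathbf a$.

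Cauchy–Schwarz now gives (6) with
$$Y_{\mathbf a}=1+e^{O(jL)}\Big(\sum_y\lambda(y)\prod_iG_1(y+a_i)^2\Big)^{1/2}.$$
The moment bound follows from Hölder's inequality and Lemma 6(a). ∎

## 6. The masses of the fibres

We first record a consequence of Kelley–Meka sifting [KM]; see also [BS].

**Lemma 8.** *Let $T\subseteq\mathbb Z$ have density at least $e^{-L^6}$ on a translate of a permissible Bohr set $E$. Then there is a regular $E_1\subseteq E$ of the same step, with rank larger by at most $L^{96}$ and radius smaller by a factor at most $e^{L^{96}}$, with the following property.*

*The set $T$ has density $\tau\ge e^{-L^6}$ on a translate of $E_1$, and*
$$\mathbb E_{x\in U,\,y\in U'}1_T(x+y)\le(1+1/L)\tau\tag{7}$$
*whenever $U,U'$ are subsets of translates of $E_1^-$ of relative density at least $e^{-L^9}$.*

*Proof.* Start with $E_1=E$, and suppose (7) fails for some $U,U'$. Put
$$E_{i+1}=E_i^-,\quad\tau_1=(1+1/L)\tau,\quad\varepsilon=L^{-2},\quad q=\lceil L^{12}\rceil,\quad\Omega(y)=\mathbb E_{x\in U}1_T(x+y).$$
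Averaging over a translate of $E_2^+$, we find $y_1$ such that
$$\Pi:=\mathbb E_{a\in y_1+E_3,\ a'\in E_4}\,\Omega(a+a')^q\ge\tfrac12e^{-L^9}\tau_1^q\ge2\varepsilon^{-1}\big((1-\varepsilon)\tau_1\big)^q.$$

Let $Z=U+y_1+E_3$ and $\beta=|Z|/|U|\le2e^{L^9}$. Choose $z_1,\dots,z_q\in Z$ independently and uniformly, and put
$$A_1=(y_1+E_3)\cap\bigcap_i(z_i-U),\qquad A_2=E_4\cap\bigcap_i(T-z_i).$$
For $a\in y_1+E_3$ and $a'\in E_4$, we have $\mathbb P(a\in A_1,\,a'\in A_2)=\beta^{-q}\Omega(a+a')^q$.

Call $(a,a')\in A_1\times A_2$ *bad* if $\Omega(a+a')<(1-\varepsilon)\tau_1$. Then
$$\mathbb E\big(|A_1||A_2|-\varepsilon^{-1}\#\{\text{bad pairs}\}\big)\ge\tfrac12\beta^{-q}\,\Pi\,|E_3||E_4|.$$
So for some choice, both $A_i$ have relative density at least $e^{-O(L^{21})}$, and at most a proportion $\varepsilon$ of the pairs are bad.

Apply Lemma 1 to $E_5$, with $K=e^{O(L^{21})}$ and $S=\{y\in A_1+A_2:\Omega(y)\ge(1-\varepsilon)\tau_1\}$. We get a regular $E'$ such that the mean of $\Omega(a+a'+x)$ over $A_1\times A_2\times E'$ is at least $(1-3\varepsilon)\tau_1$. Hence $T$ has density at least $(1+\frac1{2L})\tau$ on a translate of $E'$.

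The rank has grown by $O(L^{88})$, and the radius has shrunk by a factor $e^{O(L^{21})}$. Replace $E_1$ by $E'$ and repeat. The process stops after $O(L^7)$ steps. ∎

For the next two lemmas, fix $\Lambda\in\{B',B''\}$, a modulus $u\le R$ and a residue $b$ modulo $u$. Put
$$\lambda=u\,\mu_\Lambda1_{b+u\mathbb Z}.$$
Lemma 3(a), applied to $v_\Lambda$, gives $|(\Lambda+\Lambda^-)\cap(b+u\mathbb Z)|\le2|\Lambda|/u$. In particular $\|\lambda\|_1\le2$.

**Lemma 9.** *Let $\Theta\ge0$ be moderately bounded, with $\mathbb E_{B^+}\Theta^{r'}\le1$. Then $\varphi(y)=\mathbb E_{a\in B^+}\Theta(a)g(y+a)$ satisfies $\|\varphi\|_{L^{2m}(\lambda)}\le1+o(1)$.*

*Proof.* **Reduction to a level set.** By Lemma 6(a), $|\mathbb E_a\Theta(a)G_1(y+a)|\le(\log X)^{O(1)}$. By (3) and Parseval's identity, replacing $G_1$ by $G$ changes this average by more than $1$ at only a tiny multiple of $N$ points. So $\varphi\le e^{O(L)}$ off a set of tiny $\lambda$-measure, and $\varphi\le H$ everywhere.

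Fix $\varepsilon>0$, and let $T=\{y\in\operatorname{supp}\lambda:\varphi(y)>1+\varepsilon\}$. Since $mL=O(L^5)$, it suffices to show that $\lambda(T)<2e^{-L^6}$ for large $X$.

Suppose not. Take a regular $E\subseteq(B'')^-$ with frequency set $\Gamma$, step $u$ and radius $\gg\rho e^{-4L}$. Since $|T-E|\le2|\Lambda|/u$, the set $T$ has density at least $e^{-L^6}$ on a translate of $E$.

Lemma 8 gives $E_1$ and a set $T_1=T\cap(x_1+E_1)$ of size $\tau|E_1|$. Put $E_2=E_1^-$ and $K(a)=\mathbb E_{y\in T_1}g(y+a)$. We will show that
$$\|K\|_r\le(1+o(1))|B|^{1/r}.\tag{8}$$
By Hölder's inequality this gives $\mathbb E_{T_1}\varphi\le1+o(1)$, contradicting the definition of $T$.

**Localisation.** Write $K=|T_1|^{-1}\sum_{z\in B^+}K_z$, where
$$K_z(a)=\sum_x\mu_{E_2}(x)g(x+z)1_{T_1}(x+z-a).$$
Fix $z$ and $z'$, and let $\zeta=(\mathbb E_{a\in z'+E_2}K_z(a)^r)^{1/r}$. This vanishes unless $z\in z'+x_1+E_1^+$.

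Suppose $\zeta\ge\tau/L$. Then $\Theta_1=(K_z/\zeta)^{r-1}$ is moderately bounded, and
$$\zeta=\sum_x\mu_{E_2}(x)g(x+z)\varphi_1(x),\qquad\varphi_1(x)=\mathbb E_{a\in z'+E_2}\Theta_1(a)1_{T_1}(x+z-a)\in[0,1].$$

The set $U=\{x\in E_2:\varphi_1(x)>(1+2/L)\tau\}$ has relative density less than $e^{-L^9}$. Otherwise, (7) shows that $a\mapsto\mathbb E_{x\in U}1_T(x+z-a)$ exceeds $(1+1/L)\tau$ on at most a proportion $e^{-L^9}$ of $z'+E_2$. Its normalised $L^r$ norm is then at most $(1+2/L)\tau$, and Hölder's inequality contradicts the definition of $U$.

As $\tau^{-2p}\le e^{O(L^8)}$, it follows that $\|\varphi_1/\tau\|_{L^{2p}(\mu_{E_2})}\le1+o(1)$.

Apply Lemma 7 with $j=1$, weight $\mu_{E_2}$, and the translates of $1_{T_1}$ by integers in $[-N,N]$ as the test family. For non-exceptional $z$, and for all $z'$, Hölder's inequality gives
$$\zeta\le(1+o(1))\,\tau M(z),\qquad M(z):=\frac1L+(g*\mu_{E_2})(z)^{1-1/p}\,Y_z^{1/p}.$$
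This bound also covers the case $\zeta<\tau/L$. It holds for every $z$ if we put $M(z)=H/\tau$ at exceptional $z\in B^+$, and $M=0$ off $B^+$.

**Summation.** We have $(\mathbb E\,Y_z^r)^{1/p}=1+o(1)$. Lemma 6(b) and Hölder's inequality therefore give $\|M\|_r\le(1+o(1))|B|^{1/r}$. By Minkowski's inequality,
$$\big(\mathbb E_{a\in z'+E_2}K(a)^r\big)^{1/r}\le(1+o(1))\,M*\mu_{E_1^+}(z'+x_1).$$
Summing $r$-th powers over $z'\in\mathbb Z$ proves (8). ∎

**Lemma 10.** *Let $a_1,\dots,a_p$ be independent and uniform in $B^+$, and put $Z_j=\sum_y\lambda(y)\prod_{i\le j}g(y+a_i)$. Then $\mathbb E\,Z_p^r\le e^{o(p)}$.*

*Proof.* Fix $\mathbf a=(a_1,\dots,a_j)$ and regard $Z_{j+1}$ as a function of $a_{j+1}$. Let $\zeta$ be its normalised $L^r$ norm.

If $\zeta\ge1$, take $\Theta=(Z_{j+1}/\zeta)^{r-1}$ in Lemma 9. Then $\zeta=\sum_yh_{\mathbf a}(y)\varphi(y)$. Apply Hölder's inequality, Lemma 7 with the family $(g(\cdot+a))_{a\in B^+}$, and Lemma 9. For non-exceptional $\mathbf a$, this gives
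$$\zeta\le(1+o(1))\,Z_j^{1-1/m}\,Y_{\mathbf a}^{1/m}.$$
Exceptional $\mathbf a$ contribute a tiny amount to the $r$-th moment, since $Z_{j+1}\le2H^p$. Also $(\mathbb E\,Y_{\mathbf a}^r)^{1/m}\le e^{O(pL/m)}=1+o(1)$. Another application of Hölder's inequality yields
$$\mathbb E\,Z_{j+1}^r\le2+(1+o(1))\max(1,\mathbb E\,Z_j^r).$$
Iterate, starting from $Z_0\le2$. ∎

## 7. Fourier mass at rationals

The next lemma is a variant of the arithmetic level-$d$ inequality of [GS]. It assumes only moment bounds on $h$, not density. For a periodic function $\Phi$, let $\|\Phi\|_q$ denote the normalised norm over a period.

**Lemma 11.** *Let $h\ge0$ be finitely supported and let $Y\ge1$. Suppose that*
$$\sum_yh(y)|\Phi(y)|^n\le Y^n\|\Phi\|_{2n}^n\tag{9}$$
*for every trigonometric polynomial $\Phi$ whose frequencies have denominators at most $R$. Put $h_{u,b}=uh1_{b+u\mathbb Z}$. Then*
$$\sum_{\xi\in\mathcal R,\ \operatorname{den}\xi\le R}(\operatorname{den}\xi)^{-1/k}|\widehat h(\xi)|^2\ll Y^2\max_{u\le R,\ b}u^{-1/(4k)}\big(1+\|h_{u,b}\|_1^2\big).$$

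*Proof.* Put $\vartheta=1/(2k)$. For rough $u$ and $1\le M\le R/u$, let $\mathcal W(u,b,M)=\sum|\widehat{h_{u,b}}(\xi)|^2$. The sum is over those $\xi$ whose denominator is rough, coprime to $u$, and at most $M$. Let
$$\Xi=\max_{u,b,M}\mathcal W(u,b,M)\,u^{-\vartheta/2}M^{-\vartheta}.$$
Dyadic summation with $u=1$ shows that the sum in the lemma is $O(\Xi)$.

Fix a maximising triple and write $\mathcal W=\mathcal W(u,b,M)$. Put $\Phi(x)=\sum\widehat{h_{u,b}}(\xi)e(\xi x)$, summed over the same $\xi$. Hölder's inequality and (9) give
$$\mathcal W=\sum_yh_{u,b}(y)\Phi(y)\ll Y\|h_{u,b}\|_1^{1-1/n}\|\Phi\|_{2n}.\tag{10}$$

By the Chinese remainder theorem, regard $x$ as a tuple of independent coordinates $x_\ell$, one for each prime. Write $\Phi=\sum_I\Phi_I$, where $\Phi_I$ collects the frequencies whose denominator has set of prime factors exactly $I$. Here $|I|\le d:=\lfloor\log M/\log w\rfloor$. Put $U=\sum_I|\Phi_I|^2$.

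We use the square-function inequality of Bourgain [Bo1]:
$$\|\Phi\|_{2n}\le(8n)^{d/2}\|U\|_n^{1/2}.\tag{11}$$
For completeness, symmetrising one coordinate at a time bounds $\|\Phi\|_{2n}$ by the $L^{2n}$ norm of $\sum_I2^{|I|}\Phi_I\prod_{\ell\in I}\epsilon_\ell$, where the $\epsilon_\ell$ are independent signs. Bonami's hypercontractive inequality in the signs then gives (11); see [OD, Chapters 9–10].

To bound $U$, let $\mathcal J$ be a set of primes exceeding $w$ and not dividing $u$. Suppose $v$ has set of prime factors $\mathcal J$, and $\operatorname{den}\xi'$ is coprime to $uv$. Möbius inversion gives
$$\sum_{\operatorname{den}\xi''=v}\widehat{h_{u,b}}(\xi'+\xi'')e(\xi''x)=\sum_{v_1\mid v}\mu(v/v_1)\,\widehat{h_{uv_1,b_1}}(\xi'),$$
where $b_1\equiv b\pmod u$ and $b_1\equiv x\pmod{v_1}$. For $v\le M$, maximality gives $\mathcal W(uv_1,b_1,M/v)\le\mathcal Wv^{-\vartheta/2}$.

Apply Parseval's identity in the coordinates outside $\mathcal J$, and then Minkowski's inequality in $v$ and $v_1$. We obtain
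$$\Big(\sum_{I\supseteq\mathcal J}\mathbb E\big[|\Phi_I|^2\,\big|\,x_{\mathcal J}\big]\Big)^{1/2}\le2^{|\mathcal J|}\mathcal W^{1/2}\sum_vv^{-\vartheta/4}\le\mathcal W^{1/2}(4w^{-\vartheta/4})^{|\mathcal J|}.$$
Now let $\mathcal K$ be any set of at most $nd$ primes. Grouping the sets $I$ by $\mathcal J=I\cap\mathcal K$ gives
$$\mathbb E[U\mid x_{\mathcal K}]\le\mathcal W(1+16w^{-\vartheta/2})^{nd}\le e^d\,\mathcal W.$$
For $j\le n$, expand $j-1$ factors of $U^j$ and condition on the coordinates they involve. This shows that $\mathbb E\,U^j\le e^d\,\mathcal W\,\mathbb E\,U^{j-1}$. Hence $\|U\|_n\le e^d\,\mathcal W$.

Combining this with (10) and (11) gives
$$\mathcal W\ll Y^2\big(1+\|h_{u,b}\|_1^2\big)(8en)^d.$$
Finally, $(8en)^d\le w^{\vartheta d}\le M^\vartheta$, which gives the required bound for $\Xi$. ∎

## 8. Proof of Proposition 5

**Discarding small coefficients.** Lemma 2(b) gives
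$$\int|\widehat F/N|^{2t+1/2}\le e^{O(D)}/N,\qquad\int|\widehat\pi|^{2t+1/2}\le e^{O(D)}/N.$$
Let $\Delta=\{\theta:|\widehat\pi(\theta)|\ge e^{-CD}\}$, where $C$ is a large constant. By Hölder's inequality, the complement of $\Delta$ contributes $o(|B|)$ to the integral in Proposition 5. Also, $\Delta$ has measure at most $e^{O(D)}/N$.

Put $\omega=|\widehat g|^21_\Delta/|B^+|$. This is an even function with $\int\omega\le e^{O(D)}$. By (5), it suffices to prove that
$$\mathcal I:=\int\omega|\widehat\pi|\le1+o(1).$$

**Passing to rationals.** As in [BS, §1], we apply Hölder's inequality and then discard phases. Write $\mathcal I=\sum_y\pi(y)\psi(y)$, where $|\widehat\psi|=\omega$. By Lemma 2(a),
$$\mathcal I^p\le e^{O(L)}\sum_y\nu''(y)v'(y)|\psi(y)|^p\le e^{O(L)}\Big(1+\sum_{\xi\in\mathcal R}(\operatorname{den}\xi)^{-1/k}\big(|\widehat{v'}|*\omega^{*p}\big)(\xi)\Big).$$
Since $2|\widehat{v'}|\le|\widehat{\mu_{B'}}|^2+|\widehat{\mu_{B''}}|^2$, we may replace $|\widehat{v'}|$ by $|\widehat{\mu_\Lambda}|^2$ for some $\Lambda\in\{B',B''\}$. By the large sieve, the terms with $\operatorname{den}\xi>R$ then total at most $R^{-1/k}e^{O(pD)}=o(1)$.

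**Passing to fibres.** We now use Schoen's identity
$$\sum_{a\in\mathbb Z}\big|\widehat{h\,g(\cdot+a)}(\xi)\big|^2=\big(|\widehat h|^2*|\widehat g|^2\big)(\xi),$$
which is Parseval's identity in $a$. Put $h_{\mathbf a}=\mu_\Lambda\prod_{i\le p}g(\cdot+a_i)$. This vanishes unless every $a_i\in B^+$. Applying the identity $p$ times gives
$$\big(|\widehat{\mu_\Lambda}|^2*\omega^{*p}\big)(\xi)\le\mathbb E_{\mathbf a\in(B^+)^p}|\widehat{h_{\mathbf a}}(\xi)|^2.\tag{12}$$

We check that $h_{\mathbf a}$ satisfies (9) for all but a tiny proportion of $\mathbf a$. Normalise $\Phi$ so that $\|\Phi\|_2=1$. The frequencies of $|\Phi|^{2n}$ have moderate denominators, and its coefficients have moderate absolute sum. Since $\mu_\Lambda\le(e^D/N)1_{[-N,N]}$, it follows that
$$\sum_y\mu_\Lambda(y)|\Phi(y)|^{2n}\ll e^D\|\Phi\|_{2n}^{2n}.$$
Apply Lemma 7 with the characters of denominator at most $R$ as the test family. This gives (9) with $Y\ll Y_{\mathbf a}^{1/n}$, and $\mathbb E\,Y_{\mathbf a}^{4/n}\ll1$.

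Let $\mathcal M_{\mathbf a}$ be the maximum in Lemma 11 for $h=h_{\mathbf a}$. Since $r=24k$, Lemma 10 gives
$$\mathbb E\,\mathcal M_{\mathbf a}^{r/2}\ll\sum_{u\le R}u^{-3}\sum_{b\bmod u}\Big(1+\mathbb E\,\|(h_{\mathbf a})_{u,b}\|_1^r\Big)\le e^{o(p)}.$$
The exceptional $\mathbf a$ contribute a tiny amount to the next sum, because $\|h_{\mathbf a}\|_1\le H^p$. Lemma 11 and Hölder's inequality therefore give
$$\mathbb E_{\mathbf a}\sum_{\xi\in\mathcal R,\ \operatorname{den}\xi\le R}(\operatorname{den}\xi)^{-1/k}|\widehat{h_{\mathbf a}}(\xi)|^2\le e^{o(p)}.$$
Together with (12), this shows that $\mathcal I^p\le e^{O(L)+o(p)}$. Since $p\ge L^2$, we conclude that $\mathcal I\le1+o(1)$. This proves Proposition 5, and with it the Theorem. ∎
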